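# No percolation at criticality for the massive Gaussian free field and other correlated Gaussian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical level set of the massive Gaussian free field on $\mathbb Z^d$ has no infinite cluster, for every $d\ge2$ and every positive mass. The same holds for all lattice-symmetric ferromagnetic Gaussian fields whose correlations decay like a sufficiently high power. This includes the massless free field restricted to a coordinate subspace of large codimension. The proof does not use the Kozma–Nitzan inequality. It combines a martingale estimate that tolerates dependence with a renormalization of cluster volumes.

## 1. Introduction

Chiarini and Nitzschner [CN] showed that conditioning the Gaussian free field on disconnection shifts it, inside the disconnected region, exactly to its percolation threshold. Little is known about level sets at that threshold. The first question is whether they percolate.

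### Previous results

For the massless field on $\mathbb Z^d$ the transition is sharp [DGRS]; the massive field was studied in [R]. These works do not treat the critical level. Absence of critical percolation is known for the free field on regular trees [ČL] and on the metric graph of $\mathbb Z^d$ [L], and for classes of planar dependent models [B]. It is also known for the FK–Ising model [ADS], by methods specific to that model.

For independent percolation, Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ to a connection inequality. That inequality was proved in 2026 [A, O]; see the expositions [BR, G]. It has since been extended to random-cluster measures [JLS], and continuity has been extended to independent long-range percolation [P].

The proofs of the inequality use the fact that revealing a cluster can only lower the configuration outside it. This property is not available for Gaussian level sets, where an open cluster influences the field beyond its closed boundary. To my knowledge, the question was open for the level sets of every correlated Gaussian field considered below, in every dimension $d\ge3$.

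### Results

Let $d\ge2$. Let $J:\mathbb Z^d\to[0,\infty)$ be invariant under permutations and sign changes of the coordinates, with $\vartheta:=\sum_xJ(x)<1$. Let $\varphi$ be the centered stationary Gaussian field with covariance $g=(I-J)^{-1}=\sum_{k\ge0}J^{*k}$. Assume
$$g(x)\le C(1+|x|)^{-7d^2}.\tag{1}$$

The sites of $\omega=\{x:\varphi_x\ge h\}$ are called *open*. Let $\theta(h)$ be the probability that $0$ lies in an infinite nearest-neighbor cluster of $\omega$, and let $h_*=\sup\{h:\theta(h)>0\}$. For $t>0$ and finite $U$,
$$\mathbb P(\varphi\ge t\text{ on }U)=\mathbb P(\varphi\le -t\text{ on }U)\le e^{-(1-\vartheta)t^2|U|/2},$$
so $h_*$ is finite by the Peierls argument.

**Theorem 1.** *We have $\theta(h_*)=0$, and $\theta$ is continuous on $\mathbb R$. More precisely, if $\theta(h)>0$, then $\theta(h')>0$ for some $h'>h$. Moreover, at level $h$ the cluster of $0$ is finite with radius at least $n$ with probability at most $Ce^{-n^c}$.*

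The theorem covers the following fields.

1. **The massive free field**, for every $d\ge2$ and every mass. Take $J=\frac{\vartheta}{2d}\mathbf 1_{\{x\sim0\}}$ with any $\vartheta\in(0,1)$.
2. **The massless free field of $\mathbb Z^D$ restricted to $\mathbb Z^d\times\{0\}$**, for $D\ge7d^2+2$. Here $J$ is the first-return kernel of simple random walk to the subspace. Its mass is less than one because $D-d\ge3$, and $g(x)\le C(1+|x|)^{2-D}$.
3. **Bernoulli site percolation** ($J=0$). Here the conclusion is known and the proof is new.

**What is not proved.** The massless field on the whole of $\mathbb Z^d$, which is the setting of [CN], corresponds to $\vartheta=1$ and is not covered. The estimates of Section 2 need both $\vartheta<1$ and (1). I have not optimized the exponent in (1).

### Method

The first ingredient is a *single-contact inequality* (Proposition 8). Consider sets each of which is very likely to be connected to another of the sets. Then a given cluster is unlikely to meet exactly one of them and find it isolated. The bound does not depend on the number of sets. For independent percolation, a bound of this kind follows from [KN, Lemma 2].

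The second ingredient shows that this weak inequality is enough. We propagate through the scales the following statement: a cluster that reaches a box also reaches the neighboring box, unless its volume exceeds $v$. At each step the single-contact inequality lets us multiply $v$ by an arbitrarily large constant. Eventually $v$ exceeds the available volume and the exception disappears. What remains is a finite-size criterion.

The proof borrows several classical ideas:

- ghost fields and the last pivotal site [AB];
- local surgery at an identifiable place [DST];
- the reverse maximal inequality [Gu];
- steering [GM];
- square-root bounds on contacts between clusters [AKN];
- a reflection bound on the two-point function [C].

### Notation

We write $|\cdot|$ for the sup norm, $B(x,n)$ for its lattice balls, and $U^{+r}=\bigcup_{x\in U}B(x,r)$. The inner vertex boundary of a box $Q$ is $\partial Q$. The event "$U\leftrightarrow V$ in $W$" means that an open lattice path in $W$ joins $U$ to $V$. Unless stated otherwise, constants $c,C$ depend only on $d,J,h$. Put $b=7d^2-d-1$.

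## 2. Gaussian estimates

Replacing $J$ by $J\mathbf 1_{\{x\ne0\}}/(1-J(0))$ only multiplies $\varphi$ by a constant, so we assume $J(0)=0$. Given all other coordinates, $\varphi_x$ then has law $\mathcal N(\beta_x,1)$, where $\beta_x=\sum_yJ(y-x)\varphi_y$. The spectrum of $g$ lies in $[\frac12,\frac1{1-\vartheta}]$.

For finite $V$, the vector $\varphi_V$ has precision matrix $I-J_V$. Here $J_V\ge0$ is the substochastic kernel of the $J$-walk observed on $V$. In particular, the density of $\varphi_V$ is log-supermodular. We use two standard facts.

- **(G1)** Condition finitely many $\varphi_x$ to lie in intervals, possibly single points. The resulting law is positively associated, and it is stochastically increasing in the endpoints of the intervals. These are the FKG and Holley–Preston inequalities; see [KR].
- **(G2)** Condition a Gaussian vector with covariance at most $\kappa I$ on a convex set of positive probability. Then every function that is 1-Lipschitz for the Euclidean norm has variance at most $\kappa$, and it is sub-Gaussian about its mean with variance proxy $\kappa$; see [Le].

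A *conditioned law* is a measure
$$\mu=\mu_h^{S,\eta}=\mathbb P(\,\cdot\mid\omega\cap S=\eta),\qquad \eta\subset S,\ S\text{ finite}.$$
We write $\mu[\cdot]$ for expectation, including over auxiliary independent randomness. **All bounds in this section are uniform in $S$ and $\eta$.** By (G1), conditioned laws are positively associated and increasing in $\eta$.

**Lemma 2 (finite energy).** *There is $\alpha>0$ such that $\alpha\le\mu(x\in\omega)\le1-\alpha$ for $x\notin S$. Also, $\mu(|\varphi_x|>t)\le Ce^{-t}$ for all $x$ and $t$.*

*Proof.* Let $a=\sup_x\mu[|\varphi_x|]$, which is finite. An $\mathcal N(\beta,1)$ variable, possibly conditioned on a half-line with endpoint $h$, has absolute mean at most $|\beta|+|h|+1$. Hence $a\le\vartheta a+|h|+1$, so $a$ is uniformly bounded. The tail bound follows from (G2). The first claim follows because $|\beta_x|\le2a$ with probability at least $1/2$. ∎

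Applying the lemma with a larger conditioning set gives, for local events $E$ and $y\notin S$,
$$\mu(y\notin\omega,\ \omega\cup\{y\}\in E)\le\alpha^{-1}\mu(E).\tag{2}$$

The next lemma bounds the effect of closing one site by an independent deletion of nearby sites.

**Lemma 3 (thinning).** *There is $\gamma:\mathbb Z^d\to[0,1]$ with $\gamma(x)\le C(1+|x|)^{-b}$ and the following property. Let $\mathcal M_y$ contain each $x$ independently with probability $\gamma(x-y)$, independently of $\omega$. For $y\notin S$, the law of $\omega$ under $\mu(\cdot\mid y\notin\omega)$ dominates the law of $\omega\setminus\mathcal M_y$ under $\mu(\cdot\mid y\in\omega)$.*

*Proof.* It suffices to work in a finite set $V\supset S\cup\{y\}$. Sample $\varphi$ from $\mu(\cdot\mid y\in\omega)$. Independently, sample $s$ from the law of $\varphi_y$ under $\mu(\cdot\mid y\notin\omega)$. Put $t=\varphi_y-s>0$ and $H(x)=g(x-y)/g(0)$.

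Given $(\varphi_y,s)$, the field $\varphi-tH$ is the original Gaussian field conditioned to equal $s$ at $y$, with the half-line constraints on $S$ shifted downwards. By (G1) and averaging, its law is dominated by $\mu(\cdot\mid y\notin\omega)$. Its level set is $\omega\setminus\mathcal D$, where
$$\mathcal D=\{x:h\le\varphi_x<h+tH(x)\}.$$
It remains to dominate $\mathcal D\cap V$ by independent marks, conditionally on $\omega\cap V$.

Condition also on $\varphi_y$ and $s$. Reveal one at a time whether the sites $x\in(\omega\cap V)\setminus\{y\}$ belong to $\mathcal D$. When $x$ is examined, the information about the other sites consists of interval constraints whose endpoints are at least those of $(-\infty,h)$. Under these constraints alone, $\varphi_x$ has density at most $1$. By (G1) and Lemma 2, it exceeds $h$ with probability at least $\alpha$. So the conditional probability that $x\in\mathcal D$ is at most $tH(x)/\alpha$.

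Thus $\mathcal D\cap V$ is dominated by $B(y,\rho)\cup\mathcal M'$. Here $\rho=t^{1/(d+1)}$, and the independent set $\mathcal M'$ contains each $x$ independently with probability $1\wedge(|x-y|^{d+1}H(x)/\alpha)$.

By Lemma 2, given $\omega\cap V$, the probability that $\rho\ge\ell$ is at most $C\exp(-\ell^{d+1}/2)$. Let $\mathcal M''$ contain $B(y,\ell_0)$, and contain every other site $x$ independently with probability $|x-y|^{-b}$. For $\ell>\ell_0$, it contains $B(y,\ell)$ with probability at least $\exp(-C\ell^d\log\ell)$, with $C$ independent of $\ell_0$. For large $\ell_0$, therefore, $\mathcal M''$ dominates $B(y,\rho)$. Take $\mathcal M_y=\mathcal M'\cup\mathcal M''$. ∎

Let the sets $\mathcal M_y$ be independent, and put $\mathcal M_U=\bigcup_{y\in U}\mathcal M_y$. For $x\notin U$,
$$\mathbb P(x\in\mathcal M_U)\le C\operatorname{dist}(x,U)^{d-b}.\tag{3}$$
Let $U$ be finite and disjoint from $S$, and let $\sigma\subset U$. Closing the sites of $\sigma$ one at a time gives, for every decreasing local event $E$,
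$$\mu(E\mid\omega\cap U=\emptyset)\le\mu(\omega\setminus\mathcal M_U\in E\mid\omega\cap U=\sigma).\tag{4}$$
Now apply (4) to $\mathbb P$ with $U=S$, average over $\sigma$, and use monotonicity in $\eta$. For an increasing event $E$ that depends on a finite set $W$ disjoint from $S$, this gives
$$\mu(E)\ge\mathbb P(E)-C|W|\operatorname{dist}(W,S)^{d-b}.\tag{5}$$

**Lemma 4 (continuity).** *Let $\Lambda$ be finite and disjoint from $S$, and let $t>0$. The laws of the level sets in $\Lambda$ under $\mu_h^{S,\eta}$ and $\mu_{h+t}^{S,\eta}$ are within total variation distance $C(\Lambda)t$.*

*Proof.* By inclusion–exclusion, it suffices to compare the probabilities that a set $U\subset\Lambda$ is open. By (G1) and the density bound,
$$\mu_{h+t}^{S,\eta}(\varphi\ge h+t\text{ on }U)\ge\mu_h^{S,\eta}(\varphi\ge h+t\text{ on }U)\ge\mu_h^{S,\eta}(\varphi\ge h\text{ on }U)-|U|t.$$
Let $V=S\cup\Lambda$. The law of $\varphi_V-t$ under $\mu_{h+t}^{S,\eta}$ has density proportional to $\exp(-t\langle(I-J_V)\mathbf 1,\varphi_V\rangle)$ with respect to $\mu_h^{S,\eta}$. This density is decreasing. By positive association, the left side above is at most $\mu_h^{S,\eta}(\varphi\ge h\text{ on }U)$. ∎

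The last estimate of this section is our substitute for the BK inequality.

**Lemma 5 (disjoint occurrences).** *Let $\mathcal P$ be a finite family of finite subsets of $\mathbb Z^d$. Let $\mathcal M$ be a random set with independent coordinates, independent of $\omega$. Let $N$ be the maximal number of pairwise disjoint members of $\mathcal P$ that are open and meet $\mathcal M$. If $\mu(N\le k)\ge\varepsilon$ for an integer $k\ge0$, then*
$$\mu[N]\le C_*(k+1)\varepsilon^{-2}.$$

*Proof.* On a finite set containing $S$ and all members of $\mathcal P$, write $\varphi=\zeta+\xi$. Here $\xi$ is i.i.d. $\mathcal N(0,1/4)$, and $\zeta$ is an independent Gaussian vector. The conditioning that defines $\mu$ is convex in $(\zeta,\xi)$.

Given $\zeta$, the pair $(\omega,\mathcal M)$ has a product law $P_\zeta$, with $\omega$ deterministic on $S$. Shifting $\xi$ off $S$ and using Cauchy–Schwarz gives, for every event $E$,
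$$P_\zeta(E)\le e^{2\|\zeta-\zeta'\|_2^2}P_{\zeta'}(E)^{1/2}.$$

The set $\mathcal A=\{\zeta':P_{\zeta'}(N\le k)\ge\varepsilon/2\}$ has $\mu$-probability at least $\varepsilon/2$. For $\zeta'\in\mathcal A$, the BK inequality for product measures [BK] gives
$$P_{\zeta'}(N\ge j(k+1))\le e^{-j\varepsilon/2}.$$
Let $\Delta$ be the Euclidean distance from $\zeta$ to $\mathcal A$. Then $P_\zeta(N\ge j(k+1))\le e^{2\Delta^2-j\varepsilon/4}$, and hence
$$\mu[N\mid\zeta]\le C(k+1)(1+\Delta^2)/\varepsilon.$$
By (G2), $\operatorname{Var}_\mu\Delta\le C$. Since $\mu(\Delta=0)\ge\varepsilon/2$, it follows that $\mu[\Delta^2]\le C/\varepsilon$. ∎

## 3. Two consequences of percolation

**In Sections 3–5 we assume $\theta(h)>0$.**

A *face orthant* of $B(0,k)$ is an image of $\{k\}\times[0,k]^{d-1}$ under a symmetry of the cube.

**Lemma 6.** *For every $\delta>0$ there is $r$ such that, for every $k>r$ and every face orthant $O$ of $B(0,k)$,*
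$$\mathbb P(B(0,r)\leftrightarrow O\text{ in }B(0,k))\ge1-\delta.$$

*Proof.* By symmetry and positive association, the failure probability raised to the power $d2^d$ is at most $\mathbb P(B(0,r)\not\leftrightarrow\infty)$. The field is ergodic, so this tends to $0$ as $r\to\infty$. ∎

**Lemma 7.** *Let $\mu$ be a law conditioned on $S$, and let $\operatorname{dist}(x,S)=\ell\ge1$. With $\mu$-probability at least $c\ell^{-4d^2}$, an open path in $B(x,5\ell)\setminus S$ joins $x$ to a lattice neighbor of $S$.*

*Proof.* Since $\theta(h)>0$, for each $k\ge1$ there is $z$ with $z_1=k$ and $\mathbb P(0\leftrightarrow z\text{ in }B(0,k))\ge ck^{1-d}$. Reflect in the hyperplane $\{z_1=k\}$ and use positive association. This joins $0$ to $2ke_1$ with probability at least $ck^{2-2d}$. Do this in each coordinate, correcting parities by opening single sites. We obtain
$$\mathbb P(x\leftrightarrow y\text{ in }B(x,2\ell))\ge c\ell^{-2d(d-1)}\qquad\text{if }|x-y|\le\ell.\tag{6}$$

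We now induct on $\ell$. For $\ell$ below a large constant, the claim follows from Lemma 2. For larger $\ell$, put
$$k=\lfloor\sqrt\ell\rfloor,\qquad W=\{z\in B(x,2\ell):\operatorname{dist}(z,S)\ge k\}.$$
By (6), with $\mathbb P$-probability at least $c\ell^{-2d(d-1)}$, the site $x$ is joined in $W$ to a site at distance exactly $k$ from $S$. The error term in (5) is $O(\ell^{d-(b-d)/2})$, which is negligible in comparison. Hence some $z\in W$ with $\operatorname{dist}(z,S)=k$ satisfies
$$\mu(x\leftrightarrow z\text{ in }W)\ge c\ell^{-2d^2+d}\ge\ell^{-2d^2}.$$
Apply the induction hypothesis at $z$ and use positive association. This gives the lower bound $\ell^{-2d^2}\cdot ck^{-4d^2}\ge c\ell^{-4d^2}$, for a path within distance $2\ell+5k\le5\ell$ of $x$. ∎

## 4. The single-contact inequality

### Setups

A *setup* on a box $\Lambda=B(x_0,L)$, $L\ge2$, consists of two things:

- a conditioned law $\mu$ whose conditioning set $S$ is disjoint from $\Lambda$;
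- a graph on $\Lambda\cup\{o\}$, consisting of the lattice edges of $\Lambda$ and arbitrary extra edges with both ends in $\partial\Lambda\cup\{o\}$.

The extra vertex $o$ is always open. Let $X\subset\Lambda$ be the set of sites joined to $o$ by open paths of this graph. Let $\bar X$ consist of $X$ and all sites adjacent in the graph to $X\cup\{o\}$. Put $\Lambda'=B(x_0,L/2)$.

Setups have a **restriction property**. Let $\Lambda_1\subset\Lambda\setminus\partial\Lambda$ be a box, and let $\Lambda_1\subset W\subset\Lambda$. Let $X_W$ be the cluster of $o$ that uses only sites of $W$. Conditionally on $\omega$ in $\Lambda\setminus\Lambda_1$, the set $X_W\cap\Lambda_1$ is the cluster of a setup on $\Lambda_1$. The extra edges of that setup record the open connections through $W\setminus\Lambda_1$.

### Terminals

Fix a setup and a finite list $(T_i)$ of subsets of $\Lambda'$, called *terminals*.

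- A *link* is a self-avoiding lattice path in $\Lambda'$, with at least two sites, whose ends lie in terminals with different indices.
- A terminal is *isolated* if it is disjoint from all the other terminals and no open link has an end in it. This is a decreasing event.
- A terminal is *$\delta$-good* if it is isolated with $\mu$-probability at most $\delta$.

**Proposition 8.** *Let $0<\delta<1/e$. Let $E$ be the event that $X$ meets exactly one terminal, and that this terminal is $\delta$-good and isolated. Then*
$$\mu(E)\le C(\log(1/\delta))^{-1/4},$$
*uniformly in the box, the setup and the terminals.*

For $U\subset\Lambda$, let $N(U)$ be the maximal number of disjoint open links that meet $\mathcal M_U$. It is increasing in $U$. We need two lemmas about it.

**Lemma 9.** *At most $(4d+2)N(U)$ terminals are isolated in $\omega\setminus\mathcal M_U$ but not in $\omega$.*

*Proof.* For each such terminal $T_i$, choose an open link with an end $x_i\in T_i$. The points $x_i$ are distinct, and every open link that ends at some $x_i$ meets $\mathcal M_U$.

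Consider a component of $\omega\cap\Lambda'$ that contains $k\ge1$ of the points $x_i$. If $k=1$, it contains the chosen link.

If $k\ge2$, take a rooted spanning tree of the component. Choose a deepest vertex whose subtree contains at least two of the points. This subtree contains at most $2d+1$ of them. Join two of them inside the subtree, delete the subtree, and repeat. At most one point is left at the end. We obtain at least $(k-1)/(2d+1)\ge k/(4d+2)$ disjoint open links, all of which meet $\mathcal M_U$. Now sum over the components. ∎

**Lemma 10.** *Let $Z$ be the event that $X$ meets some terminal. Then $\mu[N(\bar X);Z^c]\le C$.*

*Proof.* Let $\Gamma$ be the union of the open links. On $Z^c$, it is disjoint from $\bar X$. Put
$$a_\ell=\sum_{x\in\Lambda'}\mu(Z^c,\ x\in\Gamma,\ \operatorname{dist}(x,\bar X)=\ell).$$
Since $N(\bar X)\le|\Gamma\cap\mathcal M_{\bar X}|$, the bound (3) gives
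$$\mu[N(\bar X);Z^c]\le C\sum_{\ell\ge1}\ell^{d-b}a_\ell.$$
We have $d-b+4d^2+2d\le-3$, so it suffices to prove
$$a_\ell\le C\ell^{4d^2+2d}.\tag{7}$$

For $\ell>L/12$, this follows from $a_\ell\le|\Lambda|$. Let $\ell\le L/12$, so that $B(x,6\ell)\subset\Lambda$ for all $x\in\Lambda'$.

Given $X$, the configuration has a conditioned law with conditioning set $S\cup\bar X$. The event $\{x\in\Gamma\}$ is increasing. By Lemma 7 and positive association, at the cost of a factor $c\ell^{-4d^2}$ we may also require an open path
$$\pi\subset B(x,5\ell)\setminus\bar X$$
from $x$ to a lattice neighbor of some $y\in\bar X$. The site $y$ is closed, since otherwise the end of $\pi$ would lie in $\bar X$. It is adjacent to $X\cup\{o\}$.

Open $y$. Now $Z$ holds, and $y$ is pivotal: closing it destroys $Z$. In any configuration in $Z$, all self-avoiding open paths from $o$ to the terminals visit the pivotal sites in the same order. Let $z^*$ be the last pivotal site, when there is one.

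In the new configuration we can reach a terminal by going through $X$ to $y$, then along $\pi$ to $x$, and then along either half of an open link through $x$. The two halves share only $x$. So every pivotal site lies in $X\cup\{y\}\cup\pi$, where $X$ denotes the old cluster. Those in $X$ precede $y$. Hence $z^*\in B(x,6\ell)$.

By (2),
$$c\ell^{-4d^2}a_\ell\le\alpha^{-1}\sum_{x\in\Lambda'}\sum_{y\in B(x,6\ell)}\mu(z^*\text{ exists and lies in }B(x,6\ell))\le C\ell^{2d}.$$
This proves (7). ∎

**Proof of Proposition 8.** Put $\varepsilon=(\log(1/\delta))^{-1/4}$ and $k=\lceil1/\varepsilon\rceil$.

*Step 1: on $E$, few links pass near $X$.* Keep each terminal independently with probability $1/2$. On $E$, each open link joins two terminals other than the one met by $X$. With probability $1/8$, these two are kept and the one met by $X$ is discarded. Lemma 10, applied to the kept terminals, therefore gives $\mu[N(\bar X);E]\le C$. Hence
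$$\mu(E,\ N(\bar X)>k)\le C\varepsilon.\tag{8}$$

*Step 2: a stopped exploration.* Explore $X$ one site at a time. At each step, reveal the first unrevealed site, in a fixed order, that is adjacent to $o$ or to a revealed open site. Let $S_t$ be the set revealed after $t$ steps. The process is frozen when it ends, so $S_{|\Lambda|}=\bar X$. The conditional law $\mu_t$ after $t$ steps is a conditioned law. The sets $\mathcal M_y$ are never revealed.

Put $n_t=\mu_t[N(S_t)]$, so that $n_0=0$. We have $N(U\cup\{y\})\le N(U)+|\mathcal M_y|$, and each outcome of a step has probability at least $\alpha$. Hence
$$n_{t+1}\le\alpha^{-1}(n_t+C).$$
Let $\Theta=C_*(k+1)\varepsilon^{-2}$. Let $\tau$ be the first time at which $n_t>\Theta$, or $|\Lambda|$ if there is no such time. Then $n_\tau\le C\varepsilon^{-3}$.

If $n_\tau>\Theta$, Lemma 5 gives $\mu_\tau(N(S_\tau)\le k)<\varepsilon$. Since $N(S_\tau)\le N(\bar X)$, this and (8) yield
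$$\mu(E,\ n_\tau>\Theta)\le C\varepsilon.\tag{9}$$

*Step 3: the running maxima are small in total.* For each $\delta$-good terminal $T_i$, consider the martingale
$$u_t(i)=\mu_t(T_i\text{ is isolated}).$$
Let $\bar u_t(i)$ be the value at $U=S_t$ of the function
$$U\mapsto\mu(T_i\text{ is isolated}\mid\omega\cap U=\emptyset).$$
By monotonicity, $u_s(i)\le\bar u_s(i)\le\bar u_t(i)$ for $s\le t$. By (4) and Lemma 9,
$$\sum_i(\bar u_t(i)-u_t(i))\le(4d+2)n_t.$$
Put $u^*(i)=\max_{t\le\tau}u_t(i)$. Optional stopping gives
$$\sum_i\mu[u^*(i)-u_0(i)]\le\sum_i\mu[\bar u_\tau(i)-u_\tau(i)]\le C\varepsilon^{-3}.\tag{10}$$

*Step 4: the reverse maximal inequality.* Fix $i$ and drop it from the notation. We have $u_0\le\delta$ and $u_{t+1}\le u_t/\alpha$. For $s\in(\delta,\sqrt\delta)$, let $\sigma$ be the first time at which $u_t>s$. Then
$$\mu[u_\tau;u_\tau>\sqrt\delta]\le\mu[u_\tau;\sigma\le\tau]=\mu[u_\sigma;\sigma\le\tau]\le\frac s\alpha\,\mu(u^*>s).$$
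Divide by $s$ and integrate over $(\delta,\sqrt\delta)$:
$$\frac\alpha2\log(1/\delta)\,\mu[u_\tau;u_\tau>\sqrt\delta]\le\mu[u^*-u_0].$$
By (10) and the choice of $\varepsilon$,
$$\sum_i\mu[u_\tau(i);u_\tau(i)>\sqrt\delta]\le C\varepsilon.\tag{11}$$

On $\{n_\tau\le\Theta\}$, the exploration is complete at time $\tau$, so the terminals met by $X$ are known. Then $\mu_\tau(E)$ is either $0$ or equal to $u_\tau(i)$ for a single $\delta$-good index $i$. By (11),
$$\mu(E,\ n_\tau\le\Theta)\le\sqrt\delta+C\varepsilon.$$
Together with (9), this proves the proposition. ∎

## 5. Increasing the volume

**Proposition 11.** *For all $F\ge1$ and $\varepsilon>0$ there is $\delta>0$ such that, for every $r$, there is $v_0$ with the following property. Consider a setup and sets $A,T$ with $A^{+r}\cup T\subset\Lambda'$. Suppose that each $a\in A$ satisfies*
$$B(a,r)\cap T\ne\emptyset\quad\text{or}\quad\mu(B(a,r)\leftrightarrow T\text{ in }\Lambda')\ge1-\delta.\tag{12}$$
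*Then, for all $v\ge v_0$,*
$$\mu\big(X\cap T=\emptyset,\ |X^{+r}\cap A|>v,\ |X^{+r}|\le Fv\big)\le\varepsilon.$$

*Proof.* Call this event $\mathcal E$, and put $\lambda=1/(2Fv)$. Let $G$ contain each site of $A$ independently with probability $\lambda$. Take as terminals $T$ and the balls $B(a,r)$, $a\in G$. By (12), these balls are $\delta$-good.

Let $Z$ be the event that $X$ meets a terminal. For each $\omega\in\mathcal E$, the event $Z^c$ has probability at least $1/2$ over $G$.

Call $a\in X^{+r}\cap A$ *free* if $B(a,r)$ is disjoint from the terminals and is not joined to them by an open path in $\Lambda'$. Let $N_1$ be the number of free points, and let $N_2$ be the number of other points of $X^{+r}\cap A$. Then
$$\frac v2\,\mu(\mathcal E)\le\mu[N_1;Z^c]+\mu[N_2;Z^c,|X|\le Fv].\tag{13}$$

*Free points.* Suppose that $Z^c$ holds and $a$ is free. After adding $a$ to $G$, the event $E$ of Proposition 8 holds, and $a$ can be recovered as the only point of the new set in $X^{+r}$. Adding $a$ multiplies the probability of $G$ by $\lambda/(1-\lambda)$. Hence
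$$\lambda\,\mu[N_1;Z^c]\le C(\log(1/\delta))^{-1/4}.\tag{14}$$

*Other points.* If $a$ is counted by $N_2$, then $\omega\cup B(a,r)\in Z$. Fix $G$ and a residue class modulo $(2r+1)\mathbb Z^d$. The balls of radius $r$ centered in this class, intersected with $\Lambda$, tile $\Lambda$.

Explore $X$ tile by tile. At each step, reveal a tile containing a graph neighbor of the part of $X\cup\{o\}$ found so far. Every tile that meets $X$ is eventually revealed. At most $2d|X|$ of the revealed tiles lie in $\Lambda'$.

Let $\mu_t$ be the conditional law after $t$ steps, and put $f_t=\mu_t(Z)$. If $Q$ is the next tile, positive association gives
$$\mu_t(Z\mid Q\subset\omega)-f_t\ge\mu_t(Z^c,\ \omega\cup Q\in Z).$$
Since $\mu_t(Q\subset\omega)\ge\alpha^{|Q|}$, the right side is at most $\alpha^{-|Q|}\mu_t[|f_{t+1}-f_t|]$.

Sum over the first $\lfloor2dFv\rfloor$ steps at which a tile in $\Lambda'$ is revealed. The martingale $f_t$ has expected quadratic variation at most $1$. Apply Cauchy–Schwarz, sum over the residue classes, and average over $G$. This gives
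$$\mu[N_2;Z^c,|X|\le Fv]\le C(r)\sqrt{Fv}.\tag{15}$$

Combining (13)–(15),
$$\mu(\mathcal E)\le CF(\log(1/\delta))^{-1/4}+C(r)\sqrt{F/v}.$$
Choose $\delta$ first, and then $v_0$. ∎

## 6. Renormalization and proof of Theorem 1

Put $R=2d+4$ and $K=160dR$. In this section, $C_0,\dots,C_3$ depend only on $d$.

For a fixed $r$, an integer $m\ge1$ and $v\in[1,\infty]$, define
$$p_h(m,v)=\sup\mu\big(X\cap B(0,m)\ne\emptyset,\ X\cap B(me,m)=\emptyset,\ |X^{+r}|\le v\big).$$
The supremum is over setups at level $h$ on $B(0,Rm)$, and over $e\in\{\pm e_1,\dots,\pm e_d\}$. The quantity $p_h(m,\infty)$ does not depend on $r$.

Given $m$, put $M=4Rm$ and $n=4dM$, so that $10n=Km$. Define the lattice sets
$$A=[-3M,2n]\times[-3M,3n]^{d-1},\qquad T=A\cap\{y:y_1\ge n\}.$$
Let
$$q_h(m,v)=\sup\mu\big(X\cap B(0,M)\ne\emptyset,\ X\cap T=\emptyset,\ |X^{+r}|\le v\big),$$
where the supremum is over setups on $B(0,10n)$.

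The next two lemmas are purely geometric, and they hold at every level $h$.

**Lemma 12 (two attempts).** *If $m\ge r$, every setup on $B(0,10n)$ satisfies*
$$\mu\big(X\cap B(0,M)\ne\emptyset,\ X\cap T=\emptyset,\ |X^{+r}\cap A|\le v\big)\le C_1p_h(m,v)^2.$$

*Proof.* Let $Q_t=[-t,n+t]\times[-t,t]^{d-1}$. For $t\in\{3M/2,5M/2\}$, let $\Sigma_t=m\mathbb Z^d\cap\partial Q_t$. These two shells have the following properties.

- Each $\Sigma_t$ is connected under steps $\pm me_j$.
- The balls $B(z,m)$, $z\in\Sigma_t$, cover $\partial Q_t$. The one centered at $(n+t)e_1$ lies in $T$.
- The boxes $B(z,Rm)$ lie inside $Q_{2M}$ for the inner shell, and outside $Q_{2M}$ for the outer shell. Their $r$-neighborhoods lie in $Q_{3M}\subset A$.

Say that a set $Y$ *fails* on a shell if the shell contains neighbors $z,z'$ with
$$Y\cap B(z,m)\ne\emptyset,\qquad Y\cap B(z',m)=\emptyset,\qquad|(Y\cap B(z,Rm))^{+r}|\le v.$$

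Let $W=\Lambda\setminus Q_{2M}$. On the event in the lemma, $X_W$ meets $\partial Q_{5M/2}$ and $X$ meets $\partial Q_{3M/2}$, while neither meets $T$. So $X_W$ fails on the outer shell and $X$ fails on the inner shell.

By the restriction property and a union bound, the first failure has probability at most $C(d)p_h(m,v)$. It is determined by $\omega\cap W$. For the same reason, the second failure has probability at most $C(d)p_h(m,v)$ conditionally on $\omega\cap W$. ∎

**Lemma 13 (steering).** *We have $p_h(Km,v)\le C_2q_h(m,v)$.*

*Proof.* Write $m'=Km=10n$ and $w=m'e$. Suppose that $X$ meets $B(0,m')$ but not $B(w,m')$. Choose $y\in X$ minimizing
$$\Phi(y)=\sum_{j=1}^d(|y_j-w_j|-4n)_+.$$
Then $\Phi(y)\le2dm'$. Choose $z\in M\mathbb Z^d$ with $y\in B(z,M)$. We have $|z|\le(2d+2)m'$, so $B(z,10n)$ lies in $B(0,Rm')$ and avoids its boundary.

Some coordinate $i$ satisfies $|y_i-w_i|>10n$. Take a lattice symmetry that sends $0$ to $z$ and the first axis to the $i$-th axis. Choose its signs so that, in each coordinate $j$, the positive direction points from $y_j$ towards $w_j$. Let $T'$ be the image of $T$.

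In moving from $y$ to any $y'\in T'$, the displacement towards $w$ lies in $[n-M,2n+M]$ in coordinate $i$. In each other coordinate it lies in $[-4M,3n+M]$. Thus the $i$-th term of $\Phi$ decreases by at least $n-M$, and each other term increases by at most $4M$. Since $n=4dM$, we get $\Phi(y')<\Phi(y)$. Therefore $X\cap T'=\emptyset$.

The number of possible pairs $(z,T')$ depends only on $d$. The restriction property in $B(z,10n)$ and a union bound finish the proof. ∎

Let $C_0=C_1C_2$. Taking $v=\infty$ and $r=0$, we obtain, at every level $h$ and for every $m$,
$$p_h(Km,\infty)\le C_0\,p_h(m,\infty)^2.\tag{16}$$

**Proposition 14.** *If $\theta(h)>0$, then $\inf_mp_h(m,\infty)=0$.*

*Proof.* Fix $0<\varepsilon\le1/(4C_0)$, and put $F=K^{d+1}$. Choose the remaining parameters in this order:

1. $\delta$ from Proposition 11, for the factor $F$ and the error $\varepsilon/(2C_2)$;
2. $r$ from Lemma 6, for the error $\delta/2$;
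3. $v_0$ from Proposition 11.

We check that (12) holds for the sets $A,T$ above, for all large $m$ and every setup on $B(0,10n)$. Let $a\in A$ with $B(a,r)\cap T=\emptyset$. Then $k=n-a_1$ lies in $(r,n+3M]$.

Since $2k\le3n+3M$, for each $j\ge2$ one of the intervals $[a_j-k,a_j]$ and $[a_j,a_j+k]$ lies in $[-3M,3n]$. So $T$ contains a face orthant of $B(a,k)$. Also $B(a,k)\subset B(0,5n)=\Lambda'$. Lemma 6 and (5) give
$$\mu(B(a,r)\leftrightarrow T\text{ in }\Lambda')\ge1-\delta/2-Cn^{2d-b}\ge1-\delta$$
for all $m\ge m_0$, if $m_0$ is large enough. We take $m_0\ge\max(r,v_0)$.

Split the event defining $q_h(m,Fv)$ according to whether $|X^{+r}\cap A|\le v$. Bound one part by Lemma 12 and the other by Proposition 11. Lemma 13 then gives
$$p_h(Km,Fv)\le C_0\,p_h(m,v)^2+\varepsilon/2\qquad(m,v\ge m_0).\tag{17}$$

A cluster that reaches $B(0,m_0)$ from $\partial B(0,Rm_0)$ has more than $m_0$ sites, so $p_h(m_0,m_0)=0$. By (17) and induction,
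$$p_h(K^jm_0,\,F^jm_0)\le\varepsilon\qquad\text{for all }j\ge0.$$
Since $F>K^d$, for large $j$ we have $F^jm_0\ge|B(0,RK^jm_0+r)|$. The volume constraint is then automatically satisfied, so $p_h(K^jm_0,\infty)\le\varepsilon$. ∎

**Proof of Theorem 1.** Given $m$, put $m_j=K^jm$ and $L_j=2Rm_j$. We claim that, at every level $h'$,
$$\mathbb P\big(0\leftrightarrow\partial B(0,L_j),\ 0\not\leftrightarrow\partial B(0,L_{j+1})\big)\le C_3\,p_{h'}(m_j,\infty).\tag{18}$$
On this event, the cluster of $0$ meets some ball $B(z,m_j)$ with $z\in m_j\mathbb Z^d$ and $|z|=L_j$. Move outwards along a coordinate direction. We find such a grid point $z$, with $L_j\le|z|\le L_{j+1}$, for which $B(z,m_j)$ is met and a neighboring ball is not.

The box $B(z,Rm_j)$ does not contain $0$. Conditioning on the rest of $B(0,2L_{j+1})$ produces a setup on this box, in which $o$ represents the origin. A union bound proves (18).

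Now suppose $\theta(h)>0$, and fix
$$0<\varepsilon<\min\{1/(4C_0),\ \theta(h)/(8C_3)\}.$$
By Proposition 14, choose $m$ with $p_h(m,\infty)\le\varepsilon$. By Lemma 4, there is $h'>h$ such that $p_{h'}(m,\infty)\le2\varepsilon$ and, at level $h'$,
$$\mathbb P(0\leftrightarrow\partial B(0,L_0))\ge\theta(h)/2.$$
By (16), $p_{h'}(m_j,\infty)\le2\varepsilon\cdot2^{-j}$. Summing (18) over $j$ gives
$$\theta(h')\ge\theta(h)/2-4C_3\varepsilon>0.$$
Thus $\{h:\theta(h)>0\}$ is open, and $\theta(h_*)=0$.

At level $h$, (16) also gives $C_0p_h(m_j,\infty)\le2^{-2^j}$. Summing the tail of (18) proves the stretched-exponential bound.

It remains to prove continuity. The function $\theta$ is nonincreasing and is a decreasing limit of continuous functions, so it is left-continuous. It vanishes on $[h_*,\infty)$. For $h<h_*$, right-continuity follows from the argument of van den Berg and Keane [BKe], as follows.

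The infinite cluster at level $h$ is unique, by finite energy and the Burton–Keane theorem [BuK]. It therefore contains the infinite cluster of a fixed level in $(h,h_*)$. If $0$ lies in the former, it is joined to the latter by a finite path, and almost surely $\varphi>h$ on this path. So $0$ also lies in an infinite cluster at some level above $h$. ∎
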